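# Every large integer is a sum of two smooth numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked whether, for every $\varepsilon>0$, every large integer $N$ is a sum of two integers with no prime factor exceeding $N^\varepsilon$. We answer this affirmatively. The best previous exponent was $0.244\ldots$. The proof uses the dispersion method. Its only non-classical input is the recently proved zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(1)=1$. Erdős asked whether every large $N$ can be written as $a+b$ with $a,b\ge1$ and $P^+(ab)\le N^\varepsilon$ (see [EG] and [Bl, Problem 334]).

Balog [Ba] obtained every exponent above $4/(9\sqrt e)=0.2695\ldots$ in 1989. Jain [J] recently lowered this to $103/(256\sqrt e)=0.2440\ldots$, and mentions a draft with a further numerical improvement. Jain also makes one summand $(\log N)^{O(1)}$-smooth, a feature we do not recover. We show that every positive exponent is admissible.

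**Theorem 1.** Every sufficiently large integer $N$ is a sum of two positive integers $a,b$ with
$$P^+(ab)\le \exp\Big(10^6\,\frac{\log N\,\log\log\log N}{\log\log N}\Big)=N^{o(1)}.$$

We use the following result, from a September 2026 preprint that is accompanied by a Lean formalization.

**Theorem Q (quasi-Riemann hypothesis, OpenAI [O1]).** No Dirichlet $L$-function has a zero with $\Re s>7/8$.

Theorem Q enters only in Case 2 of Lemma 5. Some input of this kind is unavoidable. If $N\equiv3\pmod4$ is prime and $a+b=N$, then one of $a,b$ is a quadratic non-residue modulo $N$. So Theorem 1 implies Vinogradov's least non-residue conjecture for these primes. To our knowledge, Erdős's question was open even under GRH.

Theorem 1 follows from a more general statement. Put
$$B=\sqrt{\log N},\qquad L=\exp B,\qquad M=N/(12L),\qquad c=10^{-5}.$$

**Theorem 2.** Let $N$ be sufficiently large and have no prime factor $\le 2L$. Let $\mathcal A\subset(M,2M]$ be any set of at least $M(\log N)^{-c}$ integers. Let $\mathcal S\subset\mathbb N$ satisfy:

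1. $t\in\mathcal S\iff pt\in\mathcal S$, for every prime $p\le2L$;
2. there is $\theta\in[(\log N)^{-c},1]$ such that $\big|\#(\mathcal S\cap[1,x])-\theta x\big|\le xB^{-1/2}$ for $NL^{-2}\le x\le N$.

Then $N=mn+qt$ with $m\in\mathcal A$, $t\in\mathcal S$ and $1\le n,q\le2L$.

### The method

Our first Cauchy–Schwarz follows the dispersion method as in Maynard's theorem on triply well-factorable weights [M], which refines [BFI]. There one splits the modulus into three factors and places each factor inside or outside the successive mean squares. The sizes are chosen to balance diagonal against off-diagonal terms.

Our arrangement resembles this three-way split. Here we may choose the moduli ourselves, and we study $mn\equiv N\pmod{qp_1p_2}$.

- The factor $q$ goes outside the first Cauchy–Schwarz. It is just smaller than $n$, so that $n_1-n_2=qf$ with $f$ short.
- The factor $p_1$ is taken out of the second mean square. This enlarges the diagonal by a factor we can afford.
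- The factor $p_2$ stays inside and deals with the remaining characters.

All three factors have size $N^{o(1)}$, and no Kloosterman sums appear. Three other ideas replace them.

- Small factors are absorbed into $t$ by the substitution $u_1=n_1t_2$, $u_2=n_2t_1$. This is used in OpenAI's proof of the joint Dickman law for $n$ and $n+1$ [O2]. For us it gives $u_1-u_2=Nf$.
- The condition $n_1\equiv n_2\pmod f$ is removed by a second moment, using that integers with a divisor near $L$ are sparse. This is in the spirit of Hooley [Ho].
- The resulting variance modulo $N$ is bounded by the method of Matomäki and Radziwiłł [MR]; see also [Te, KMT].

The related works [O2, LWW, Hu] treat fixed shifts. A remark in [LWW] suggests, without details, that its result on $\mu(p+2)$ extends to large shifts under Theorem Q. We use no result from these three papers.

## 2. Theorem 2 implies Theorem 1

Let $y=y(N)$ be the bound in Theorem 1. First suppose that $N$ has no prime factor $\le y$.

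Let $\Psi(x,y)$ count the $y$-smooth integers up to $x$, and let $\varrho$ be Dickman's function. By [T, Ch. III.5],
$$\Psi(x,y)=x\varrho(\log x/\log y)+O(x/\log y)\qquad(x\ge y\ge2).$$
Also $|\varrho'|\le1$, and $\varrho(u)=u^{-(1+o(1))u}$ as $u\to\infty$. Hence
$$\theta:=\varrho(\log N/\log y)=(\log N)^{-10^{-6}+o(1)},$$
and $\Psi(x,y)=\theta x+O(xB/\log y)$ for $NL^{-2}\le x\le N$.

We have $y>2L$ and $B/\log y=o(B^{-1/2})$. So Theorem 2 applies with $\mathcal S$ the set of $y$-smooth numbers and $\mathcal A=\mathcal S\cap(M,2M]$. Take $a=mn$ and $b=qt$.

For general $N$ we argue as in [J]. Write $N=N_1N_2$, where $N_1$ is the largest $y$-smooth divisor of $N$.

If $N_2=1$, use $N=N/p+(p-1)N/p$ for any prime $p\mid N$. Otherwise $N_2>y$ is large, and $y(N_2)\le y$. The first case then gives $N_2=a+b$ with $P^+(ab)\le y$, and $N=N_1a+N_1b$. ∎

## 3. Notation and standard estimates

From now on $N,\mathcal A,\mathcal S,\theta$ are as in Theorem 2. Put
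$$\ell=\log B,\quad F=B^{1/2},\quad Q=L/F,\quad X=NF,$$
$$P_1=B^{1/50},\quad P_2=B^{100},\quad z=\exp(\ell^2).$$
Thus $z$ exceeds every fixed power of $B$. We write $U\lesssim V$ for $|U|\ll\ell^{O(1)}V$.

An integer is *rough* if it has no prime factor $\le z$. Let $\mathcal N$ be the set of squarefree rough integers in $(L,2L]$. Let $\mathcal P_j$ be the set of primes in $(P_j,2P_j]$. Define
$$\omega(u)=\#\{p\mid u: z<p\le2L\},\qquad \nu(u)=\#\{p\mid u:p\in\mathcal P_1\cup\mathcal P_2\},$$
$$\kappa(u)=\#\{(p_1,p_2)\in\mathcal P_1\times\mathcal P_2:p_1p_2\mid u\},\qquad w(u)=\#\{n\in\mathcal N:n\mid u\}.$$
Then $\kappa\le\nu^2$ and $w\le2^{\omega}$. Call $u$ *good* if $|\omega(u)-2\ell|\le\ell/10$, and *bad* otherwise. For good $u$ we have $w(u)\le B^{3/2}$.

The hypothesis on $N$ gives $\sum_{p\mid N}1/p\ll B^2/L$. It also gives the following fact.

(∗) *If $1\le f\le z$, and $a\mid u+Nf$ and $b\mid u$ are composed of primes in $(z,2L]$, then $(a,b)=1$.*

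Let $g=1_{\mathcal S}-\theta$. Then $|g|\le1$, and $g(kt)=g(t)$ whenever $P^+(k)\le2L$. By partial summation, for real $\xi$,
$$\sum_{t\le x}g(t)t^{i\xi}\ll(1+|\xi|)xB^{-1/2}\qquad(NL^{-3/2}\le x\le N).\tag{1}$$

**Primes.** Theorem Q, the explicit formula [D, §§19–20] and partial summation give, for non-principal $\chi$ modulo $r$,
$$\sum_{P<p\le2P}\chi(p)p^{i\xi}\ll(1+|\xi|)P^{7/8}\log^2(rP)\qquad(P\ge2).\tag{2}$$

**Rough numbers.** Put $Z=\exp(\ell^5)$, and let $x\ge Z$ and $f\le z$. By the fundamental lemma of the sieve [FI, Ch. 6], each reduced class modulo $f$ contains
$$\big(1+O(B^{-30})\big)\frac{x}{\phi(f)}\prod_{p\le z}\Big(1-\frac1p\Big)$$
rough integers up to $x$. In particular $|\mathcal N|\gg L/\ell^2$. Also, for non-principal $\psi$ modulo $f$ and any interval $I\subset[x,2x]$,
$$\sum_{k\in I,\ k\text{ rough}}\psi(k)k^{i\xi-1}\ll(1+|\xi|)B^{-30}.\tag{3}$$

**Multiplicative functions.** Let $h\ge0$ be multiplicative and bounded by the divisor function $\tau$. Shiu's theorem [S] states that, for $x\ge2$, $r\le x^{1/2}$ and $(a,r)=1$,
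$$\sum_{t\le x,\ t\equiv a\,(r)}h(t)\ll\frac{x}{\phi(r)\log x}\exp\Big(\sum_{p\le x}\frac{h(p)}p\Big).$$
For $1/2\le s\le2$ this gives
$$\sum_{k\le x,\ k\text{ rough}}s^{\omega(k)}\ll x(\log 2x)^{s-1}\qquad(1\le x\le2L).\tag{4}$$

Now let $n\le4L^2$ be rough, $r\in\mathcal N\cup\{1\}$, $(a,r)=1$ and $x\ge N^{1/2}$. Take $h(t)=2^{\nu(t)}s^{\omega(nt)-\omega(n)}$. Since $\sum_{z<p\le2L}1/p=\ell+O(\log\ell)$ and $\sum_{p\mid n}1/p\ll1$, we obtain
$$\sum_{t\le x,\ t\equiv a\,(r)}2^{\nu(t)}s^{\omega(nt)}\lesssim s^{\omega(n)}B^{s-1}\frac xr.\tag{5}$$

**Moments of $\nu$.** Fix $j$, and let $u$ run over $J\ge z$ consecutive terms of a progression with rough common difference. Then
$$\sum_u\nu(u)^j\ll_jJ.\tag{6}$$
Indeed, after expanding the power, a tuple of primes with least common multiple $k\le z$ contributes at most $2J/k$, and $\sum_{p\in\mathcal P_1\cup\mathcal P_2}1/p\ll1$. By Cauchy–Schwarz, the same bound holds for products of powers of $\nu$ and $\kappa$ along two such progressions.

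## 4. Divisors of size $L$

**Lemma 3.** Let $N^{2/3}\le x\le10X$ and $1\le f\le z$.

(a) $\displaystyle\sum_{u\le x}\nu(u)^2\nu(u+Nf)^2w(u)w(u+Nf)\ll x$.

(b) $\displaystyle\sum_{u\le x;\ u,\,u+Nf\text{ good}}\kappa(u)^2\kappa(u+Nf)^2\ll xB^{-0.63}$.

(c) $\displaystyle\sum_{u\le x,\ u\text{ good}}\nu(u)^2w(u)^2\ll xB^{0.46}$.

(d) There are $\beta(n)\ge0$ with $\sum_{n\in\mathcal N}\beta(n)\ll LB^{-1/500}$ such that
$$\#\{t\le x:\ t\equiv a\ (r),\ nt\text{ bad}\}\le\beta(n)x/r$$
whenever $n\in\mathcal N$, $r\in\mathcal N\cup\{1\}$ and $(a,r)=1$.

*Proof.* (a) Expand both factors $w$. By (∗) and (6), a pair $n_1,n_2\in\mathcal N$ contributes $O(x/(n_1n_2))$.

(b) If $u$ is good, then $1\le2^{-1.9\ell}2^{\omega(u)}$. Here $2^{\omega(u)}$ counts the squarefree divisors of $u$ composed of primes in $(z,2L]$. Each such divisor is at most $(2L)^{2.1\ell}=N^{o(1)}$. Expand in this way at both $u$ and $u+Nf$, and then drop the goodness conditions. By (∗) and (6), the sum is
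$$\ll2^{-3.8\ell}x\prod_{z<p\le2L}(1+1/p)^2\ll xB^{2-3.8\log2}\le xB^{-0.63}.$$

(c) If $u$ is good, then $\nu(u)^2\ll2^{2.1\ell}\,2^{\nu(u)-\omega(u)}$. Expand $w(u)^2$ and apply (5) with $s=1/2$. The sum is
$$\lesssim xB^{2.1\log2-1/2}\sum_{n,n'\in\mathcal N}\frac{2^{-\omega([n,n'])}}{[n,n']}.$$
Write $n=dk$ and $n'=dk'$ with $d=(n,n')$. The numbers $d,k,k'$ are rough and pairwise coprime, and $k,k'\in(L/d,2L/d]$. Using (4) for $k,k'$, and then for $d$ in dyadic intervals, the last sum is
$$\ll\sum_{d\le2L,\ d\text{ rough}}\frac{2^{-\omega(d)}}{d\log(4L/d)}\ll\ell B^{-1/2}.$$
Finally, $2.1\log2-1<0.46$.

(d) The indicator of the bad integers is at most $\sum_{s\in\{0.95,\,1.05\}}s^{\omega(u)-2s\ell}$. By (5), we may take
$$\beta(n)=\ell^{O(1)}\sum_ss^{\omega(n)}B^{s-1-2s\log s}.$$
By (4), $\sum_n\beta(n)\lesssim L\sum_sB^{-2(s\log s-s+1)}$. For both values of $s$ we have $2(s\log s-s+1)>0.0024$. ∎

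For a character $\psi$ modulo $f$, put
$$w(u;\psi,\xi)=\sum_{n\in\mathcal N,\ n\mid u}\psi(n)n^{i\xi}.$$

**Lemma 4.** Let $1\le f\le2F$, let $\xi_1,\xi_2$ be real, and put $T=1+|\xi_1|+|\xi_2|$. Define
$$E_f(u)=\sum_{\psi\bmod f,\ \psi\ne\psi_0}w(u+Nf;\psi,\xi_1)\,w(u;\bar\psi,\xi_2).$$
Then $\sum_{u\le5X}|E_f(u)|^2\lesssim T^2XF$.

*Proof.* Expand the square. We must count the $u\le5X$ with $[n_1,n_1']\mid u+Nf$ and $[n_2,n_2']\mid u$. By (∗), there are none unless $(n_1n_1',n_2n_2')=1$. In that case there are $5X/([n_1,n_1'][n_2,n_2'])+O(1)$.

The $O(1)$ errors total $O(F^2L^4)$. For any prime $p$,
$$\sum_{n,n'\le2L,\ p\mid nn'}\frac1{[n,n']}\ll \frac{B^3}p.$$
So dropping the coprimality condition costs $O(XF^2B^6/z)$. Therefore
$$\sum_{u\le5X}|E_f(u)|^2=5X\sum_{\psi,\psi'\ne\psi_0}C_{\xi_1}(\psi,\psi')\,C_{\xi_2}(\bar\psi,\bar\psi')+O(X),$$
where
$$C_\xi(\psi,\psi')=\sum_{n,n'\in\mathcal N}\frac{\psi(n)\bar\psi'(n')(n/n')^{i\xi}}{[n,n']}.$$
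It suffices to show that
$$C_\xi(\psi,\psi')\lesssim1_{\psi=\psi'}+(1+|\xi|)B^{-10}.\tag{7}$$

Write $n=dk$ and $n'=dk'$ with $d=(n,n')$. The conditions are that $d,k,k'$ are rough, that $k,k'\in(L/d,2L/d]$, and that $dkk'$ is squarefree. Dropping the last condition costs $O(B^3/z)$. This leaves the following sum over rough variables:
$$\sum_{d\le2L}\frac{\psi\bar\psi'(d)}d\sum_{L/d<k,k'\le2L/d}\frac{\psi(k)\bar\psi'(k')(k/k')^{i\xi}}{kk'}.$$

The terms with $d\le L/Z$ contribute $O((1+|\xi|)B^{-29})$, by (3) applied to $k$. The terms with $d>L/Z$ are trivially $O(\log Z)=O(\ell^5)$.

If $\psi\ne\psi'$, we treat the terms with $d>L/Z$ by fixing $k,k'<2Z$ and applying (3) to $d$. They then contribute $\lesssim B^{-30}$. This proves (7). ∎

## 5. A mean square modulo multiples of $N$

**Lemma 5.** Let $r=Nd$ with $1\le d\le P_1$. Let $N\le x\le5X$ and $V=x/(P_1P_2)$. For real $\xi,\xi'$, put $T=1+|\xi|+|\xi'|$ and
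$$D_j(\chi)=\sum_{p\in\mathcal P_j}\chi(p)p^{i\xi},$$
$$H(\chi)=\sum_{v\le V,\ v\text{ good}}g(v)\chi(v)v^{i\xi}\sum_{n\in\mathcal N,\ n\mid v}n^{i\xi'}.$$
Then
$$\frac1{\phi(r)}\sum_{\chi\bmod r}|D_1(\chi)D_2(\chi)H(\chi)|^2\ll T^2XFB^{-1/500}.$$

*Proof.* Put $x_1=10X/P_1$. We split the characters into three classes.

*Case 1: $\chi\neq\chi_0$ and $|D_1(\chi)|\le P_1^{19/20}$.* The coefficient of $\chi(u)$ in $D_2H$ vanishes unless $u\le x_1$ and $u$ is good. It is at most $\nu(u)w(u)$ in absolute value.

By orthogonality, the mean square of $D_2H$ is bounded by a sum over pairs $u_1\equiv u_2\pmod N$. Apply Lemma 3(c) to the diagonal, and Lemma 3(a) to each shift $Nf$ with $f\le x_1/N$. This gives
$$\frac1{\phi(r)}\sum_\chi|D_2H|^2\ll x_1B^{0.46}+\frac{x_1^2}N\ll\frac{XF}{P_1^2},$$
because $P_1B^{0.46}\le F$. So this class contributes $O(XFP_1^{-1/10})=O(XFB^{-1/500})$.

*Case 2: $\chi\ne\chi_0$ and $|D_1(\chi)|>P_1^{19/20}$.* Let $k=5000$, so that $P_1^k=P_2$. Then $1\le|D_1|^{2k}P_2^{-19/10}$. Also $|D_1|\ll P_1$, and $|D_2|\ll TP_2^{7/8}B^4$ by (2).

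The coefficients of $D_1^kH$ are supported on $u\ll x_1$ and bounded by $\nu(u)^kB^{3/2}$. By orthogonality and (6),
$$\frac1{\phi(r)}\sum_\chi|D_1^kH|^2\ll\Big(1+\frac{x_1}r\Big)B^3x_1\ll \frac{XFB^3}{P_1}.$$
So this class contributes
$$\ll T^2XF\,P_1B^{11}P_2^{-3/20}\ll T^2XFB^{-3}.$$

*Case 3: $\chi=\chi_0$.* Write $v=nt$. By Lemma 3(d), dropping the goodness condition from $H(\chi_0)$ costs $O(VB^{-1/500})$. Dropping the condition $(t,N)=1$ costs $O(VB^2/L)$.

Every $n\in\mathcal N$ is coprime to $r$. Detect $(t,d)=1$ by Möbius inversion and use the invariance of $g$. What remains is at most
$$\sum_{n\in\mathcal N}\sum_{j\mid d}\Big|\sum_{t\le V/(nj)}g(t)t^{i\xi}\Big|\lesssim TVB^{-1/2},$$
by (1). Hence $|D_1D_2H(\chi_0)|\ll TXB^{-1/500}$. Since $\phi(r)\ge\phi(N)\gg N$, this character contributes $O(T^2XFB^{-1/250})$. ∎

## 6. The dispersion estimate

Fix a smooth $W:\mathbb R\to[0,1]$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Put $\Delta=B^{-1/10000}$.

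**Proposition 6.** We have
$$\Sigma:=\sum_{m,q}W\Big(\frac mM\Big)W\Big(\frac qQ\Big)\Big|\sum_{\substack{n\in\mathcal N\\ q\mid N-mn}}(\kappa g)\Big(\frac{N-mn}q\Big)\Big|^2\ll X\Delta.$$

*Proof.* **Step 1: a change of variables.** Expanding the square gives pairs of solutions
$$mn_1+qt_1=mn_2+qt_2=N.\tag{8}$$
Since $mn_i\le N/2$, we have $N/(6Q)\le t_i\le2N/Q$.

Consider first the diagonal $n_1=n_2$. For fixed $q$ and $n_1$, the variable $t_1$ lies in at most one class modulo $n_1$, because $(n_1,N)=1$. By (6), the diagonal contributes $O(N)=O(X/F)$.

For the other terms we may assume $n_1>n_2$, by symmetry. A common prime factor of $m$ and $q$ would divide $N$ and be at most $3Q$. Thus $(m,q)=1$, and so
$$n_1-n_2=qf,\qquad t_2-t_1=mf,\qquad1\le f\le2F.$$
Put $u_1=n_1t_2$ and $u_2=n_2t_1$. Then
$$u_1-u_2=Nf,\qquad n_i\mid u_i,\qquad n_1\equiv n_2\ (f),\qquad X/6\le u_i\le4X,\tag{9}$$
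and
$$q=\frac{n_1-n_2}f,\qquad m=\frac{u_1/n_1-u_2/n_2}f.\tag{10}$$

Conversely, suppose that $1\le f\le2F$, $n_i\in\mathcal N$ and (9) holds. Define $q,m$ by (10), and put $t_2=u_1/n_1$ and $t_1=u_2/n_2$. Then (8) holds and $q$ is an integer. Also $n_1(t_2-t_1)=f(N-qt_1)$ and $(n_1,f)=1$, so $m$ is an integer.

The function $\kappa g$ is invariant under multiplication by elements of $\mathcal N$. Therefore $\Sigma$ equals $O(N)$ plus twice the sum of
$$(\kappa g)(u_1)\,(\kappa g)(u_2)\,W(m/M)W(q/Q)$$
over the tuples $(f,n_1,n_2,u_1,u_2)$ satisfying (9).

**Step 2: removing small $f$ and bad $u_i$.** Fix $f$, and consider only tuples with $W(q/Q)\ne0$. Either one of $n_1,n_2$ determines the other up to $O(Q)$ choices. By (∗), $(n_1,n_2)=1$, so $u_2$ lies in one class modulo $n_1n_2$. By (6), the number of tuples is
$$\ll LQ\cdot X/L^2=N,$$
even when they are weighted by $\kappa(u_1)^2\kappa(u_2)^2$. In particular, the terms with $f\le2\Delta F$ contribute $O(X\Delta)$.

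For fixed $f,n_1,n_2$, the integer $t_2=u_1/n_1\le4X/L$ lies in one reduced class modulo $n_2$. By Lemma 3(d), the number of tuples with given $f$ and bad $u_1$ is
$$\ll\sum_{n_1}\beta(n_1)\,Q\,X/L^2\ll NB^{-1/500}.$$
The same holds for $u_2$. By Cauchy–Schwarz and summation over $f$, all tuples with a bad $u_i$ contribute $O(XB^{-1/1000})$.

**Step 3: the smooth weight.** Fix smooth functions $\eta,W_1$ with values in $[0,1]$ as follows. The function $\eta$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. The function $W_1$ is supported in $[1/8,5]$ and equals $1$ on $[1/6,4]$. Writing $b=y_1-y_2$, define
$$\Phi(x_1,x_2,y_1,y_2)=\frac{\eta(b/\Delta)}{b}\,W\Big(\frac{x_1-x_2}b\Big)\,W\Big(\frac{12(y_1/x_1-y_2/x_2)}b\Big)\prod_{i=1}^2W(x_i)W_1(y_i).$$

We always evaluate $\Phi$ at $(n_1/L,n_2/L,u_1/X,u_2/X)$. There $b=f/F$, and the next two factors are $W(q/Q)$ and $W(m/M)$. For $n_i\in\mathcal N$, the value vanishes unless $0<f\le2F$ and $u_i\le5X$.

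Let $G(u)=\kappa(u)g(u)1_{u\text{ good}}$. Steps 1 and 2 give $\Sigma=2\Sigma'+O(X\Delta)$, where
$$\Sigma'=\frac1F\sum_{1\le f\le2F}f\sum_{u_1-u_2=Nf}G(u_1)G(u_2)\sum_{\substack{n_i\in\mathcal N,\ n_i\mid u_i\\ n_1\equiv n_2\ (f)}}\Phi.$$

The function $\Phi$ is supported in a fixed compact subset of $(0,\infty)^4$. Its partial derivatives of order $j$ are $O_j(\Delta^{-j-1})$. Mellin inversion, with eight integrations by parts, gives
$$\Phi=\int_{\mathbb R^4}\widehat\Phi(\boldsymbol\xi)\,x_1^{i\xi_1}x_2^{i\xi_2}y_1^{i\xi_3}y_2^{i\xi_4}\,d\boldsymbol\xi,\qquad\int_{\mathbb R^4}|\widehat\Phi(\boldsymbol\xi)|(1+|\boldsymbol\xi|)^2\,d\boldsymbol\xi\ll\Delta^{-9}.\tag{11}$$

Since $(n_1n_2,f)=1$, we may detect $n_1\equiv n_2\pmod f$ by characters. Write $\Sigma'=\Sigma_1+\Sigma_2$, where $\Sigma_1$ comes from the principal characters and $\Sigma_2$ from the others.

**Step 4: the non-principal characters.** Keep the ranges $f\le2F$ and $u_2\le5X$, and insert (11). This gives
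$$|\Sigma_2|\le\frac1F\int|\widehat\Phi(\boldsymbol\xi)|\sum_{f\le2F}\frac f{\phi(f)}\sum_{u\le5X}|G(u)G(u+Nf)E_f(u)|\,d\boldsymbol\xi.$$
By Cauchy–Schwarz, Lemma 3(b) and Lemma 4,
$$\Sigma_2\lesssim\Delta^{-9}(XB^{-0.63})^{1/2}(XF)^{1/2}=X\Delta^{-9}B^{-0.065}.$$
Hence $\Sigma_2\ll X\Delta$.

**Step 5: the principal characters.** Since $f/\phi(f)=\sum_{d\mid f}\mu^2(d)/\phi(d)$, we have
$$\Sigma_1=\frac1F\sum_d\frac{\mu^2(d)}{\phi(d)}S_d,\qquad S_d=\sum_{u_1\equiv u_2\ (Nd)}G(u_1)G(u_2)\sum_{n_i\in\mathcal N,\ n_i\mid u_i}\Phi.$$
Lemma 3(a) gives $S_d\ll XF/(\Delta d)$. So the terms with $d>P_1$ contribute $O(X/(\Delta P_1))$.

Now let $d\le P_1$ be squarefree. Each pair $(u_1,u_2)$ has weight at most $B^{O(1)}$. So the pairs with $(u_1,N)>1$ contribute $O(XB^{O(1)}/L)$, which is negligible.

Sort the other pairs by $d_0=(u_1,d)=(u_2,d)$. Put $u_i=d_0u_i'$ and $r=Nd/d_0$. The conditions become
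$$u_1'\equiv u_2'\pmod r,\qquad(u_1'u_2',r)=1.$$
Multiplication by $d_0$ changes neither $G$ nor the set of divisors in $\mathcal N$.

Next expand each factor $\kappa(u_i')$ as a sum over factorizations $u_i'=p_1p_2v$ with $p_j\in\mathcal P_j$. The value of $g$, the goodness condition and the divisors in $\mathcal N$ are the same for $u_i'$ as for $v$. The support of $\Phi$ allows us to impose $v\le x/(P_1P_2)$, where $x=5X/d_0$.

Insert (11), and detect the conditions on $u_1',u_2'$ by characters modulo $r$. For fixed $d_0$ and $\boldsymbol\xi$ we obtain, up to a factor of modulus one,
$$\frac1{\phi(r)}\sum_{\chi\bmod r}(D_1D_2H)(\chi)\,(D_1D_2H)(\bar\chi).$$
Here the two factors are those of Lemma 5, with $(\xi,\xi')=(\xi_3,\xi_1)$ and $(\xi_4,\xi_2)$ respectively. By Cauchy–Schwarz, Lemma 5 and (11),
$$S_d\ll\tau(d)\,\Delta^{-9}XFB^{-1/500}.$$

Summing over $d$ gives
$$\Sigma_1\lesssim X\Delta^{-9}B^{-1/500}+\frac X{\Delta P_1}\ll XB^{-0.0011}.$$
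Hence $\Sigma_1\ll X\Delta$, and the proposition follows. ∎

## 7. Proof of Theorem 2

Let $\mathcal Q$ be the set of rough integers in $(Q,2Q]$. For a function $h$, put
$$R(h)=\sum_{m\in\mathcal A}\ \sum_{q\in\mathcal Q}\ \sum_{\substack{n\in\mathcal N\\ q\mid N-mn}}(\kappa h)\Big(\frac{N-mn}q\Big).$$
It suffices to show that $R(1_{\mathcal S})=\theta R(1)+R(g)$ is positive.

We have $MQ\ll N/F$. By Cauchy–Schwarz and Proposition 6,
$$R(g)\ll(MQ\,\Sigma)^{1/2}\ll NB^{-1/20000}.\tag{12}$$

It remains to bound $R(1)$ from below. Let $\mathcal R$ be the set of products $r=qp_1p_2$ with $q\in\mathcal Q$ and $p_j\in\mathcal P_j$. Distinct triples give distinct products, so
$$R(1)=\sum_{r\in\mathcal R}\#\{(m,n)\in\mathcal A\times\mathcal N:\ mn\equiv N\ (r)\}.$$
Put $R_0=QP_1P_2$. Each $r\in\mathcal R$ lies in $(R_0,8R_0]$, is coprime to $N$, has no prime factor $\le P_1$, and satisfies $\sum_{p\mid r}1/p\ll1/P_1$. Moreover
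$$\sum_{r\in\mathcal R}\frac1r\gg\ell^{-4},\qquad\sum_{r\in\mathcal R}\frac1{\phi(r)}\ll1.$$

Detect the congruence by characters modulo $r$. The principal characters contribute at least
$$|\mathcal A||\mathcal N|\sum_{r\in\mathcal R}\frac1r-O\Big(\frac{ML}{P_1}\Big)\gg NB^{-2c}\ell^{-6}.$$

A non-principal character modulo $r$ is induced by a primitive character modulo some $r^*>P_1$. Write $r=r^*j$, and restrict $r^*$ to a dyadic interval $(K,2K]$ with $P_1\le K\le8R_0$. Then $j\asymp R_0/K$, so $\sum_j1/\phi(j)\ll1$.

For fixed $j$, Cauchy–Schwarz and the multiplicative large sieve [D, §27] give
$$\sum_{K<r^*\le2K}\frac1{\phi(r^*)}\sum_{\substack{\chi\bmod r^*\\ \text{primitive}}}\Big|\sum_{\substack{m\in\mathcal A\\(m,j)=1}}\chi(m)\Big|\Big|\sum_{\substack{n\in\mathcal N\\(n,j)=1}}\chi(n)\Big|\ll\frac{\big((M+K^2)M(L+K^2)L\big)^{1/2}}K.$$
Since $K^2\le M$, this is $O(ML/K+ML^{1/2})$. Use $\phi(r)\ge\phi(r^*)\phi(j)$, and sum over $j$ and over the $O(B)$ dyadic values of $K$. The non-principal characters contribute $O(N/P_1)$, which is negligible.

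Consequently
$$\theta R(1)\gg NB^{-4c}\ell^{-6}.$$
Since $4c<1/20000$, this dominates (12) for large $N$. Hence $R(1_{\mathcal S})>0$. This proves Theorem 2, and with it Theorem 1. ∎
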